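\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbf A}\newcommand{\bJ}{\mathbf J}
\newcommand{\sa}{\mathsf a}\newcommand{\sfb}{\mathsf b}\newcommand{\su}{\mathsf u}
\newcommand{\la}{\lessapprox}\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}

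\begin{document}

\title[Almost sure large data GWP of the Maxwell-Klein-Gordon equation]{Almost sure large data global well-posedness \\ of the energy-critical Maxwell-Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energy-critical Maxwell-Klein-Gordon equation in the Coulomb gauge is almost surely globally well-posed for the Wiener randomization of arbitrary data in $H^s\times H^{s-1}(\R^4)$ with $s>\frac12$. The statement is false for $s<\frac12$. Previously, global solutions were known only for small data and for $s$ close to $1$. The proof combines a parametrix for the random scalar field, whose bounds hold simultaneously for all connections of a given energy, with an a priori energy estimate for the remainder.
\end{abstract}

\maketitle

\section{Introduction}

For many dispersive equations, randomizing the initial data restores well-posedness below the scaling-critical regularity. For the energy-critical Maxwell-Klein-Gordon equation this has been known only for small data whose regularity is slightly below the energy. We prove almost sure global well-posedness for data of any size, in a range of regularities that is optimal up to the endpoint.

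The unknowns are a real $1$-form $A$ and a complex scalar field $\phi$ on $\R^{1+4}$, with metric $\operatorname{diag}(-1,1,1,1,1)$. We write $\p=\nabla_{t,x}$, $\nabla=\nabla_x$, and
\[
D_A=\p+iA,\qquad \Box_A=D_A^\alpha D_{A,\alpha},\qquad F_{\alpha\beta}=\p_\alpha A_\beta-\p_\beta A_\alpha,\qquad J(A,\phi)=\Im(\bar\phi D_A\phi).
\]
The equations are $\p^\beta F_{\alpha\beta}=-J_\alpha$ and $\Box_A\phi=0$. They are gauge invariant, and their scaling preserves the energy, which is at the level of $\dot H^1\times L^2$. In the Coulomb gauge $\nabla\cdot A_x=0$ they become
\begin{equation}\tag{MKG-CG}
\Box A_x=\cP J_x,\qquad \Delta A_0=J_0,\qquad \Box_A\phi=0,
\end{equation}
with $\cP$ the Leray projection. Conservation of charge gives $\Delta\p_tA_0=\nabla\cdot J_x$. The data are $(A_x,\p_tA_x)(0)=(a,b)$, which are real and divergence free, and $(\phi,\p_t\phi)(0)=(\phi_0,\phi_1)$.

The low regularity theory begins with the null structures found by Klainerman-Machedon \cite{KM} and Machedon-Sterbenz \cite{MS} in three dimensions. Selberg \cite{Se} proved local well-posedness above the energy in four dimensions. Small critical data were treated by Rodnianski-Tao \cite{RT} in dimensions $d\ge6$ and by Krieger-Sterbenz-Tataru \cite{KST} in dimension four. Global regularity for all finite energy data is due to Oh-Tataru \cite{OT1,OT2,OT3} and, independently, to Krieger-L\"uhrmann \cite{KL}.

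\subsection{Randomization procedure}
We use the Wiener randomization of \cite{ZF,LM,BOP}. Let $\varphi\in C_c^\infty(\R^4)$ be real and even with $\sum_{m\in\mathbb Z^4}\varphi(\xi-m)=1$, and put $\varphi_m=\varphi(-i\nabla-m)$. Let $g_m,\tilde g_m,h_m,\tilde h_m$ be standard complex Gaussians, independent apart from the constraints $g_{-m}=\overline{g_m}$ and $\tilde g_{-m}=\overline{\tilde g_m}$. Define
\begin{equation}\label{data}
(a^\omega,b^\omega,\phi_0^\omega,\phi_1^\omega)=\sum_{m\in\mathbb Z^4}\bigl(g_m\varphi_ma,\ \tilde g_m\varphi_mb,\ h_m\varphi_m\phi_0,\ \tilde h_m\varphi_m\phi_1\bigr).
\end{equation}
For dyadic $N$, the terms with $N\le|m|<2N$ form the \emph{$N$-block}. We denote by $(A^{<n},\phi^{<n})$ the global smooth solution of (MKG-CG) whose data are the terms of \eqref{data} with $|m|<2^n$.

\subsection{Main result}
The random data theory goes back to Bourgain \cite{B96} and Burq-Tzvetkov \cite{BT08}. For wave equations with power nonlinearities, large random data are handled by bounding the energy of the nonlinear remainder \cite{BT14} or by Bourgain's high-low method \cite{B98,CO,LM}. In the energy-critical case Pocovnicu \cite{Po} and Oh-Pocovnicu \cite{OP} combined an energy bound with deterministic stability theory. Derivative nonlinearities require the linear evolution to be adapted to the low frequencies of the solution, as in Bringmann \cite{Br}; see also Deng-Nahmod-Yue \cite{DNY}. Random geometric wave equations in low dimensions are studied in \cite{BLS,BR}.

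The closest earlier work is that of Krieger-L\"uhrmann-Staffilani \cite{KLS}. For $1-\delta_*<s<1$, with a small absolute constant $\delta_*$, they showed that $(A^{<n},\phi^{<n})$ converges to a global solution outside an event of probability $O(e^{-c/D^2})$, where $D$ is the $H^s\times H^{s-1}$ norm of the data. We remove the exceptional event, and hence the need for small data, and we lower the regularity to $s>\frac12$. The energy-level spaces $S^1$ and $Y^1$ are recalled in Section~\ref{sec:spaces}.

\begin{theorem}\label{thm:main}
Let $\frac12<s<1$. Let $(a,b)\in H^s\times H^{s-1}$ be real and divergence free, and let $(\phi_0,\phi_1)\in H^s\times H^{s-1}$. Almost surely there is a global distributional solution $(A,\phi)$ of (MKG-CG) with data \eqref{data} such that, for every $T>0$,
\[
(A_x^{<n},\phi^{<n})\to(A_x,\phi)\ \text{ in } C^0([-T,T];H^s)\cap C^1([-T,T];H^{s-1}),\qquad A_0^{<n}\to A_0\ \text{ in } Y^1[-T,T].
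\]
Moreover, the difference between $A_x^{<n}$ and the free wave with the same data converges in $S^1[-T,T]$.
\end{theorem}

As in \cite{KLS}, the solution is singled out as the limit of the canonical smooth approximations. The exponent $\frac12$ cannot be lowered.

\begin{theorem}\label{thm:sharp}
There is a pair $(\phi_0,\phi_1)$, belonging to $H^s\times H^{s-1}$ for every $s<\frac12$, such that for $a=b=0$ the sequence $A_0^{<n}(0,\cdot)$ almost surely fails to converge in $L^1_{\rm loc}(\R^4)$.
\end{theorem}

We do not settle the endpoint $s=\frac12$. Our bounds depend on $T$, so we obtain neither scattering nor the space-time bounds on the whole time axis that \cite{KLS} gives for small data.

\subsection{Overview of proof ideas}

\noindent{\it Loss of independence.} The stability constants of large finite energy solutions are not explicit. The energy of the remainder must therefore be bounded without using them. In \cite{Br,KLS} a block of the random data evolves in the field generated by the lower blocks, which is independent of it. For large data that field is not known to be close to the true one. We have to evolve each block in the true connection, which depends on the same Gaussians and is controlled only by its energy.

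\smallskip\noindent{\it A parametrix that is uniform in the connection.} As in \cite{RT,KST}, a wave moving in the direction $\eta$ receives a phase correction, namely the integral of the connection along its ray. For the $N$-block we cut the sphere of directions into about $N$ caps by a stopping time adapted to the data. We then smooth the phase until it is essentially a polynomial in $\eta$ on each cap. Khintchine's inequality holds uniformly over polynomial phases, and summing over the caps costs only $N^{1/2}$. The error made by smoothing is controlled by a weighted form of velocity averaging \cite{GLPS}. Both steps end with the factor $N^{1/2-s}$. The rough free part of the connection is removed by a complex phase, known in optics as the Rytov approximation \cite{Ta}.

\smallskip\noindent{\it Energy bound and stability.} As in the high-low method, the blocks below a large frequency $N_0$ are placed in the remainder. A modified covariant energy of the remainder then stays below $N_0$ up to time $T$. Following the scheme of \cite{Po}, we conclude with a stability estimate for a forced system, which we deduce from \cite{KST,KL,OT2}.

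\section{Preliminaries}

\subsection{Small constants and notation}
By time reversal it suffices to work on $[0,T]$ for a fixed integer $T\ge1$. We set
\[
\gamma=\tfrac13(s-\tfrac12),\qquad 0<\eps\ll\gamma .
\]
Implicit constants may depend on $s,\eps,T$, the data and $\omega$. They never depend on $n$ or $N$, and before Section~\ref{sec:proof} they do not depend on $N_0$. We write $X\la Y$ if $X\lesssim N^{C\eps}Y$ with an absolute constant $C$.

The spatial Littlewood-Paley projections are $P_M$ and $P_{\le K}$, the latter with symbol supported in $|\xi|\le2K$, and $f_{\le K}=P_{\le K}f$. A function $\Phi_N$ has \emph{frequency $\sim N$} if its spatial Fourier support lies in $N/3\le|\xi|\le5N$. We then put
\[
\Phi_N^\sharp=|\Phi_N|+N^{-1}|\p\Phi_N|.
\]
The norm of $L^p_x$ is $\|\cdot\|_p$, and $\|\cdot\|_*$ is the norm of $L^2_x+L^\infty_x\supset L^4_x$. In mixed norms time comes first. For $\eta\in\mathbb S^3$ and a $1$-form $Z$ we set $Z^\eta=Z_0+\eta\cdot Z_x$.

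\subsection{Probability theory}
We use Khintchine's inequality $\|\sum h_mz_m\|_{L^p_\omega}\lesssim\sqrt p\,(\sum|z_m|^2)^{1/2}$. Together with Bernstein's inequality on unit cubes, Sobolev embedding and the Borel-Cantelli lemma, it gives the following standard facts. Almost surely the data \eqref{data} lie in $H^s\times H^{s-1}$, and the free wave $z_N$ generated by the $N$-block of either pair of data satisfies
\begin{equation}\label{blocks}
\|z_N^\sharp\|_{L^\infty([0,T];L^2\cap L^\infty)}\la N^{-s}=N^{-\frac12-3\gamma}.
\end{equation}

\subsection{The Gauss law}
At a fixed time, let $\|\phi\|_\cH$ be the infimum of
\[
\|\p w\|_2+\sup_{N\ge1}N^{\frac12+\gamma}\|\Phi_N^\sharp\|_{L^2\cap L^4}
\]
over all decompositions $\phi=w+\sum_N\Phi_N$ with $\Phi_N$ of frequency $\sim N$. This norm controls $\|\phi\|_4$. If $g$ has frequency $\sim N$, then splitting $f$ at frequency $N/100$ and using $L^{4/3}\subset\dot H^{-1}$ gives
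\begin{equation}\label{Hm1}
\|fg\|_{\dot H^{-1}}\lesssim\bigl(N^{-1}\|f\|_4+\|P_{>N/100}f\|_2\bigr)\|g\|_4 .
\end{equation}
Hence $\|\bar\phi\,\p\phi'\|_{\dot H^{-1}}\lesssim\|\phi\|_\cH\|\phi'\|_\cH$. The Gauss law reads $(\Delta-|\phi|^2)A_0=\Im(\bar\phi\,\p_t\phi)$ and is coercive on $\dot H^1$. Using also $\Delta\p_tA_0=\nabla\cdot J_x$, we find for $(A_x,\phi)$ and $(A_x',\phi')$ in a bounded subset of $L^4\times\cH$ that
\begin{equation}\label{gauss}
\|\p A_0\|_2\lesssim1,\qquad \|\p(A_0-A_0')\|_2\lesssim\|A_x-A_x'\|_4+\|\phi-\phi'\|_\cH .
\end{equation}
By \eqref{blocks}, the truncated data converge in $L^4\times\cH$ at the rate $2^{-\gamma n}$.

\section{Function spaces and stability}\label{sec:spaces}

\subsection{Review of the deterministic theory}
On an interval $I=[t_0,t_1]$ we use the solution space $S^1$ and the source space $\cN=\mathsf N\cap L^2\dot H^{-1/2}$ of \cite{KST,OT2}. The dyadic pieces of $\mathsf N$ are $L^1L^2+X_1^{0,-1/2}$. The high modulation part of these norms varies slightly between the cited papers, which is immaterial by \cite[Section 3]{OT2}. By the same section, the $S^1$ norm over a union of adjacent intervals is controlled by the sum of the norms over the pieces. We put
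\[
\|A_0\|_{Y^1}=\|\p A_0\|_{L^\infty L^2\cap L^2\dot H^{1/2}},\qquad \cV=L^1L^2\cap L^2\dot H^{-1/2}\subset\cN,\qquad \cD=L^2\dot B^{1/6}_{6,2}.
\]
Note that $L^2\dot H^{3/2}\subset\cD\subset L^2L^8$. The prefix $\ell^1$ denotes summation over dyadic frequencies. For a $1$-form $Z$ with $\nabla\cdot Z_x=0$ let
\[
\|Z\|_\cZ=\|Z_x\|_{\ell^1S^1}+\|Z_0\|_{L^2\dot H^{3/2}}+\sup_{\|u\|_{S^1}\le1}\|Z^\alpha\p_\alpha u\|_\cN .
\]
Finally, with $\Box^{-1}$ having zero data at $t_0$, let
\[
\bJ=\tfrac12\Im(\bar\phi_1\p\phi_2+\bar\phi_2\p\phi_1),\qquad \bA=(\Delta^{-1}\bJ_0,\Box^{-1}\cP\bJ_x),\qquad \cQ(\phi_1,\phi_2)=\|\bA\|_\cZ+\|\bJ\|_{L^2\dot H^{-1/2}}.
\]

\begin{proposition}[{\cite[Sections 3, 4 and 12]{KST}}]\label{prop:KST}
The following estimates hold.
\begin{enumerate}
\item[(i)] $\|\p u\|_{L^\infty L^2}+\||\nabla|^{-1}\p u\|_\cD\lesssim\|u\|_{S^1}\lesssim\|\p u(t_0)\|_2+\|\Box u\|_\cN$.
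\item[(ii)] $\|fgh\|_{\ell^1\cV}\lesssim\|f\|_\cD\|g\|_{S^1}\|h\|_{S^1}$.
\item[(iii)] $\|Z\|_\cZ\lesssim\|\p Z_x(t_0)\|_{\dot B^0_{2,1}}+\|\Box Z_x\|_{\ell^1\cV}+\|Z_0\|_{L^1L^\infty\cap L^2\dot H^{3/2}}$.
\item[(iv)] $\cQ(\phi_1,\phi_2)\lesssim\|\phi_1\|_{S^1}\|\phi_2\|_{S^1}$. For inputs at frequencies $M_1,M_2$ and output at frequency $M$, this holds with the additional factor $(\min(M,M_1,M_2)/\max(M,M_1,M_2))^c$ for some $c>0$.
\end{enumerate}
\end{proposition}

Concerning (iv): when $M\ll M_1\sim M_2$, the quadrilinear bounds of \cite{KST} gain a power of $M/\min(M_1,M_3)$, where $M_3$ is the frequency of $u$. If $M_3/M$ is less than a small power of $M_1/M$, one uses the bilinear bounds instead, which lose only a power of $M_3/M$.

\begin{proposition}[\cite{KL,OT1,OT2,OT3}]\label{prop:large}
Coulomb data in $H^\infty$ of size at most $\mathsf E$ in $\dot H^1\times L^2$ generate a global smooth solution of (MKG-CG) with $\|(A_x,\phi)\|_{S^1}+\|A_0\|_{Y^1}\le C(\mathsf E)$. On every interval,
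\begin{equation}\label{linear}
\|u\|_{S^1}\le C(\mathsf E)\bigl(\|\p u(t_0)\|_2+\|\Box_Au\|_\cN\bigr).
\end{equation}
Moreover, $\|(\Delta-|w|^2)^{-1}f\|_{\dot H^{3/2}}\le C(\|w\|_{\dot H^1})\|f\|_{\dot H^{-1/2}}$.
\end{proposition}

The uniform bound is the main result of \cite{KL}. It passes from the decaying data considered there to $H^\infty$ data by the continuous dependence in \cite{OT1}. The estimate \eqref{linear} is part of the structure theorem in \cite[Section 5]{OT2}, and the elliptic estimate is \cite[Lemma 2.2]{OT2}.

Divisible estimates of the following kind are due to Oh-Tataru \cite{OT2}. We prove the form that we need.

\begin{lemma}\label{lem:div}
For every $\delta>0$ we have $\cQ(\phi_1,\phi_2)\le(\delta\|\phi_1\|_{S^1}+C_\delta\||\nabla|^{-1}\p\phi_1\|_\cD)\|\phi_2\|_{S^1}$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:KST}(iv) and scaling, we may assume that the three frequencies are comparable to $1$, allowing constants to depend on their ratios. Normalize $\|\phi_i\|_{S^1}\le1$. We must show that $\cQ\to0$ uniformly as $d=\|\p\phi_1\|_{L^2L^6}\to0$.

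By H\"older's and Bernstein's inequalities, $\|\bJ\|_{L^2L^2\cap L^1L^\infty}\lesssim d$. This controls $\bJ$, $\bA_0$ and the high modulation norm of $\bA_x$. If $|I|\le1$, then also $\|\bJ\|_{L^1L^2}\lesssim d$, and we are done. Otherwise Sobolev embedding in time gives $\|\p\phi_1\|_{L^\infty L^6}\lesssim d^{1/2}$. Extending $\phi_1$ by free waves and cutting off at unit distance from $I$, we may assume that $I=\R$ and $\|\p\phi_1\|_{L^2L^6}\lesssim d^{1/2}$.

Let $f=\cP\bJ_x$, which is a null form. By \cite[Sections 3 and 12]{KST}, it remains to bound $f$ in $\mathsf N$ and in the norm
\[
\sup_j2^{-3j/4}\Bigl(\sum_\kappa\|P_\kappa Q_jf\|_{L^1L^\infty}^2\Bigr)^{1/2}.
\]
Here $Q_j$ localizes to modulation $2^j$ and $\kappa$ runs over caps of size $\min(1,2^{j/2})$. Both norms are dominated by the $L^1L^2$ norm.

Fix $j_0<0$. If an input has modulation at least $2^{j_0}$, put it in $L^2L^3$ by interpolation and put the other input in $L^2L^6$. This gives $O_{j_0}(d^{1/4})$ in $L^1L^2$. If the output has modulation at least $2^{j_0}$, H\"older's inequality gives $O_{j_0}(d^{1/2})$ in both norms.

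In the remaining case let $2^j$, $j<j_0$, be the largest modulation. The frequencies are collinear up to an angle $O(2^{j/2})$, so the null form gains $2^{j/2}$. The $S^1$ norm controls the square sums over caps of the inputs in $L^\infty L^2$ and, with the Bernstein gain $2^{j/4}$, in $L^2L^\infty$. If an input has modulation $2^j$, we get $2^{j/2}2^{-j/2}2^{j/4}$ in $L^1L^2$. If the output does, we get the same bound in $X_1^{0,-1/2}$, and $2^{-3j/4}2^{j/2}2^{j/2}$ in the second norm. These terms sum to $O(2^{j_0/4})$.
\end{proof}

\begin{lemma}\label{lem:rays}
If $Z$ is smooth and bounded, then $|\int_{I'}Z^\eta(t,x+t\eta)\,dt|\lesssim\|Z\|_{\cZ[I]}$ for all $I'\subset I$, $x\in\R^4$ and $\eta\in\mathbb S^3$.
\end{lemma}
\begin{proof}
Let $u_\lambda=e^{-it|\nabla|}(e^{i\lambda\eta\cdot x}f)$ with $\hat f\in C_c^\infty$ and $\|f\|_2=1$. The energy estimate and duality give
\[
\Bigl|\int_{I'}\!\int\lambda^{-1}Z^\alpha\p_\alpha u_\lambda\,\bar u_\lambda\,dx\,dt\Bigr|\lesssim\|Z\|_\cZ .
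\]
As $\lambda\to\infty$ the left side tends to $|\int_{I'}\int Z^\eta(t,x+t\eta)|f(x)|^2\,dx\,dt|$. Now let $|f|^2$ concentrate at a point.
\end{proof}

\subsection{Stability of the forced system}
Consider smooth solutions $v=(B,w)$, with $\nabla\cdot B_x=0$ and $B_x,w\in C^\infty_tH^\infty_x$, of
\begin{equation}\label{forced}
\Box B_x=\cP(J_x+H_x),\qquad\Delta B_0=J_0+H_0,\qquad\Delta\p_tB_0=\nabla\cdot(J_x+H_x),\qquad\Box_Bw=G,
\end{equation}
where $J=J(B,w)$. We measure the forcing and the distance between two solutions by
\begin{align*}
\|(G,H)\|_\cF&=\|G\|_\cV+\|\cP H_x\|_{\ell^1\cV}+\|H\|_{L^2\dot H^{-1/2}}+\|\Delta^{-1}H_0\|_{L^1L^\infty},\\
d_I(v,v')&=\|B-B'\|_\cZ+\|\p_t(B_0-B_0')\|_{L^2\dot H^{1/2}}+\|w-w'\|_{S^1},\\
d_t(v,v')&=\|\p(B_x-B_x')(t)\|_{\dot B^0_{2,1}}+\|\p(w-w')(t)\|_2 .
\end{align*}

\begin{proposition}\label{prop:stab}
For every $\mathsf E$ there are $\delta_0,C_*>0$ with the following property. Let $v,v'$ solve \eqref{forced} on $I$, with $\p v$ and $\p v'$ bounded by $\mathsf E$ in $L^\infty L^2$. If both forcings have norm at most $\delta_0$ in $\cF$ and $d_{t_0}(v,v')\le\delta_0$, then $\|(B_x,w)\|_{S^1}\le C_*$ and
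\[
d_I(v,v')\le C_*\bigl(d_{t_0}(v,v')+\|(G-G',H-H')\|_\cF\bigr).
\]
\end{proposition}
\begin{proof}
Let $\tilde v=(\tilde B,\tilde w)$ be the solution of (MKG-CG) with the Cauchy data of $(B_x,w)$ at $t_0$. Let $\delta$ be small depending on $\mathsf E$. By Proposition~\ref{prop:large} and Lemma~\ref{lem:div}, we can cut $I$ into $O_{\mathsf E,\delta}(1)$ intervals $I'$ on which
\[
\cQ(\tilde w,u)\le\delta\|u\|_{S^1},\qquad\|\tilde B\|_\cD+\|\tilde w\|_\cD\le\delta .
\]
Suppose that $d_{I'}(v,\tilde v)$ and $d_{I'}(v',\tilde v)$ are at most $\delta$. Then $v$ and $v'$ obey the same two bounds, up to a constant. Write $Z=B-B'$, $z=w-w'$ and $d=d_{I'}(v,v')$. Let $e$ be the distance at the left endpoint of $I'$ plus the norm of the difference of the forcings. In what follows constants depend only on $\mathsf E$.

We have
\[
J-J'=\bJ(w+w',z)+|w|^2Z+(|w|^2-|w'|^2)B'.
\]
The first term has $\cQ(w+w',z)\lesssim\delta d$. By Proposition~\ref{prop:KST}(ii), the last term and $|w|^2Z_x$ are $O(\delta d)$ in $\ell^1\cV$. Moving $|w|^2Z_0$ to the left side of the Gauss law, the elliptic estimate gives $\|Z_0\|_{L^2\dot H^{3/2}}\lesssim\delta d+e$. Thus $|w|^2Z_0$ is $O(\delta d+e)$ in $\ell^1\cV$. Applying Proposition~\ref{prop:KST}(iii) to $Z-\bA(w+w',z)$, and using the third equation in \eqref{forced}, we get
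\[
\|Z\|_\cZ+\|\p_tZ_0\|_{L^2\dot H^{1/2}}\lesssim\delta d+e .
\]
The operator $\Box_B-\Box_{B'}$ maps $S^1$ to $\cN$ with norm controlled by the left side. Indeed, its first order part is covered by the definition of $\cZ$. Its zeroth order part maps into $\cV$ by H\"older's inequality, with $\p_tZ_0\in L^2L^{8/3}$, $Z\in L^2L^8$, and the other factors in $L^2L^8\cap L^\infty L^4$. Now apply \eqref{linear} to
\[
\Box_{\tilde B}z=G-G'-(\Box_B-\Box_{\tilde B})z-(\Box_B-\Box_{B'})w'.
\]
This gives $d\lesssim\delta d+e$, and hence $d\lesssim e$.

We use this estimate first for the pairs $(v,\tilde v)$ and $(v',\tilde v)$. If $\delta_0$ is small, a continuity argument and induction over the intervals $I'$ show that the assumed closeness to $\tilde v$ holds throughout. We then use it for $(v,v')$.
\end{proof}

\section{The ``probabilistic'' parametrix}\label{sec:param}

\subsection{The main estimates}
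Let $N_0$ be a large dyadic number and put $E=N_0$. This will be the a priori bound for the energy. Let $A^r$ be the free wave generated by the blocks $N_0\le N<2^n$ of $(a^\omega,b^\omega)$, with $A^r_0=0$. For $N_0\le N<2^n$ put
\[
K=N^{1/2}\ge E^{1/2},\qquad A^r_N=P_{\le N^{1-\eps}}A^r .
\]
Note that $A^r_N$ does not depend on $n$. Let $u_N$ be the free wave generated by the $N$-block of $(\phi_0^\omega,\phi_1^\omega)$. We consider smooth $1$-forms $B$ on $[0,T']\times\R^4$, $T'\le T$, with $B(t)\in\dot H^1$, and the two conditions
\[
\text{(H1)}\quad\|\nabla B\|_{L^\infty L^2}\le2E^{1/2},\qquad\qquad\text{(H2)}\quad\|\p_tB\|_{L^\infty L^2}\lesssim E .
\]
Differences are measured in the norm
\[
\|Z\|_\cB=\|\p Z\|_{L^\infty L^2}+\sup_{I\subset[0,T'],\,x,\,\eta}\Bigl|\int_IZ^\eta(t,x+t\eta)\,dt\Bigr| .
\]

\begin{proposition}\label{prop:param}
There is $q>2$ such that the following holds almost surely, for all large $N_0$ and all $N\ge N_0$. To every real $B$ one can assign a function $\Phi_N=\Phi_N[B]$ of frequency $\sim N$, whose value at time $t$ depends only on $B|_{[0,t]}$. Under (H1) it satisfies, at each time and for every function $f$,
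\begin{gather}
\|\Phi_N^\sharp\|_\infty\lesssim N^{-2\gamma},\qquad\|\Phi_N^\sharp\|_4\lesssim N^{-\frac12-2\gamma}E^{1/4},\label{P1}\\
\|f\Phi_N^\sharp\|_2\lesssim N^{-\frac12-2\gamma}\bigl(\|f\|_*+K^{-1}\|\nabla f\|_*\bigr),\label{P2}\\
\Phi_N(0)=u_N(0),\qquad\|\p_t(\Phi_N-u_N)(0)\|_2\lesssim N^{-2\gamma}.\label{P3}
\end{gather}
Under (H1) and (H2), the error $\cR_N=\Box_{A^r_N+B_{\le K}}\Phi_N$ satisfies
\begin{equation}\label{P4}
\|\cR_N\|_{L^qL^2}\lesssim N^{-2\gamma}E^{1/2}.
\end{equation}
If $B$ and $B'$ both satisfy (H1) and (H2), then $\Phi_N[B]-\Phi_N[B']$ and $\cR_N[B]-\cR_N[B']$ obey these bounds (with $u_N$ omitted), multiplied by $\|B-B'\|_\cB$.
\end{proposition}

The exceptional null set does not depend on $B$, so $B$ may be any function of the Gaussians.

The wave $u_N$ is a sum of four families, coming from the two components of the data and the two half waves. We treat $\sum_mh_me^{-it|\nabla|}f_m$ with $f_m=\frac12\varphi_m\phi_0$. The others are handled in the same way, with the direction of propagation reversed for $e^{it|\nabla|}$. All sums run over $N\le|m|<2N$. Put
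\[
c_m=\|f_m\|_2,\qquad\eta_m=m/|m|,\qquad\vartheta_m(t,x)=m\cdot x-|m|t,\qquad e^{-it|\nabla|}f_m=e^{i\vartheta_m}\tilde u_m .
\]
Then $\sum c_m^2\lesssim N^{-2s}$, and every derivative of $\tilde u_m$ is $O(c_m)$ in $L^2_x\cap L^\infty_x$. With $(\xi^\alpha)=(|m|,m)$ we define
\[
\cL_A=e^{-i\vartheta_m}\Box_Ae^{i\vartheta_m}=\Box_A+2i\xi^\alpha D_{A,\alpha}.
\]
Then $\cL_0\tilde u_m=0$, and
\begin{equation}\label{leibniz}
\cL_{A+A'}(fg)=(\cL_Af)g+f\cL_{A'}g+2D_A^\alpha f\,D_{A',\alpha}g .
\end{equation}

\subsection{The rough potential}

\begin{lemma}\label{lem:rytov}
There are functions $\rho_m$, independent of the Gaussians $h,\tilde h$ and with Fourier support in $|\zeta|\le N/10$, such that $\rho_m(0)=\tilde u_m(0)$ and almost surely, for all $N\ge N_0$ with $N_0$ large,
\[
\||\rho_m|+|\p\rho_m|+|\cL_{A^r_N}\rho_m|\|_{L^\infty(L^2\cap L^\infty)}\la c_m .
\]
The derivatives of $\rho_m$ of order at most three are $O(N^Cc_m)$ in the same norm.
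\end{lemma}
\begin{proof}
If $\cL_0\sigma=-2i\,m\cdot A^r_N$, then
\[
\cL_{A^r_N}e^{i\sigma}=-(A^r_N+\p\sigma)^\alpha(A^r_N+\p\sigma)_\alpha\,e^{i\sigma}.
\]
The symbol of $\cL_0$ is $(\tau-\tau_+)(\tau-\tau_-)$ with $\tau_\pm=|m|\pm|m+\zeta|$. For a Fourier mode $\hat Ae^{i\tau t+i\zeta\cdot x}$ of $A^r_N$, where $\tau=\pm|\zeta|$ and $1\lesssim|\zeta|\ll N$, we take the solution
\[
\hat\sigma=\frac{-2i\,m\cdot\hat A}{\tau-\tau_+}\cdot\frac{e^{i\tau t}-e^{i\tau_-t}}{\tau-\tau_-}.
\]
Let $\beta$ be the angle between $m$ and $\zeta$. Then $|\tau-\tau_+|\sim N$, and the identity $(\tau-\tau_+)(\tau-\tau_-)=-2(|m|\tau+m\cdot\zeta)$ gives $|\tau-\tau_-|\gtrsim|\zeta|\sin^2\beta$. The Coulomb condition gives $|m\cdot\hat A|\le|m||\hat A|\sin\beta$. Therefore
\[
|\hat\sigma|\lesssim\sin\beta\,\min\bigl(T,(|\zeta|\sin^2\beta)^{-1}\bigr)|\hat A|\lesssim|\zeta|^{-1/2}|\hat A|,\qquad|\widehat{\p\sigma}|\lesssim|\zeta|^{1/2}|\hat A| .
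\]
Since $(a,b)\in H^{1/2}\times H^{-1/2}$, Khintchine's inequality and Bernstein's inequality on unit cubes bound $\sigma$ and $\p\sigma$ by $C\sqrt p$ in $L^p_{\omega,t,x}$. Take $p=\log N$. Sobolev embedding then costs only a constant. By Chebyshev's inequality and the Borel-Cantelli lemma, almost surely $|\sigma|+|\p\sigma|\lesssim\sqrt{\log N}$ for all $N_0$, $N$ and $m$. In particular $|e^{i\sigma}|\la1$.

Set $\rho_m=\tilde u_mP_{\le N/40}e^{i\sigma}$. Each spatial derivative of $e^{i\sigma}$ costs at most $CN^{1-\eps}\log N$. Hence the projection changes $e^{i\sigma}$ by $O(N^{-100})$ in $C^3_{t,x}$. The bounds follow from \eqref{leibniz}.
\end{proof}

\subsection{Caps adapted to the data}
Project the eight faces of $[-1,1]^4$ radially onto $\mathbb S^3$. A \emph{cap} $\kappa$ of size $\theta=\theta_\kappa\in[N^{-1},N^{-\eps}]$ is the image of a half-open dyadic subcube of side $\theta$ of a face. Polynomials and derivatives in $\eta$ refer to the coordinates on that face. We write $m\in\kappa$ if $\eta_m\in\kappa$, and let $\eta_\kappa$ be the center of $\kappa$. Put
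\[
\nu(\kappa)=\sum_{m\in\kappa}c_m^2,\qquad\lambda=N^\eps\theta\le1,\qquad\Lambda_\kappa(\zeta)^2=\lambda^2|\zeta-(\zeta\cdot\eta_\kappa)\eta_\kappa|^2+\lambda^4|\zeta|^2 .
\]
For $1\le\mu\le K$ call $\kappa$ \emph{light} if
\begin{equation}\label{light}
\nu(\kappa)\le\mu^{-2}\max_{\kappa'\supseteq\kappa}\theta_{\kappa'}^{-2}\nu(\kappa').
\end{equation}
Subcaps of light caps are light, and so is every cap of size at most $1/\mu$. The maximal light caps thus form a partition $\cT_\mu$ of the sphere, which becomes finer as $\mu$ increases.

\begin{lemma}\label{lem:caps}
A ball of radius $\Theta\ge N^{-1}$ meets $\la1+\mu^2\Theta^2$ caps of $\cT_\mu$. For every $\tau\in\R$ and $\zeta\ne0$,
\begin{equation}\label{slab}
\sum_{\kappa\in\cT_\mu}\nu(\kappa)\theta_\kappa^2\sup_{\eta\in\kappa}\Bigl\langle\frac{\tau+\eta\cdot\zeta}{\Lambda_\kappa(\zeta)}\Bigr\rangle^{-2}\la\mu^{-2}N^{-2s}.
\end{equation}
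\end{lemma}
\begin{proof}
Fix a cap $\kappa'$ of size $\Theta$. A subcap that is not light has mass greater than $\mu^{-2}\Theta^{-2}\nu(\kappa')$, so there are at most $\mu^2\Theta^2$ of these of each size. Every element of $\cT_\mu$ strictly inside $\kappa'$ is a child of such a subcap. There are $O(\log N)$ sizes, and a ball is covered by $\la1$ caps of size $\lesssim\Theta$. This proves the first claim.

For \eqref{slab} we may assume $|\tau|\le|\zeta|$. Write $\tau=-|\zeta|\cos\beta_0$ and $\beta=\angle(\eta,\zeta)$. Then $r=|\beta-\beta_0|$ is the distance from $\eta$ to a round, possibly degenerate, $2$-sphere $\Sigma\subset\mathbb S^3$. For $\eta\in\kappa$,
\[
|\tau+\eta\cdot\zeta|\gtrsim|\zeta|\,r(\sin\beta+r),\qquad\Lambda_\kappa(\zeta)\la|\zeta|\,\theta(\sin\beta+\theta).
\]
So the supremum in \eqref{slab} is $\la j^{-2}$ if $\kappa$ has distance at least $j\theta$ from $\Sigma$, $j\ge1$. At most $Cj(\Theta/\theta)^2$ caps of size $\theta$ in $\kappa'$ lie within $2j\theta$ of $\Sigma$. Hence $\sum_{\kappa\subseteq\kappa'}\theta_\kappa^2\sup\langle\cdots\rangle^{-2}\la\Theta^2$. Insert \eqref{light}, replace the maximum by a sum, and use $\sum_{\kappa'}\nu(\kappa')\la N^{-2s}$.
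\end{proof}

\subsection{A uniform Khintchine inequality}
Fix an integer $d\ge300/\eps$. An \emph{atom} on $\kappa$ is a sequence $(\sfb_m)_{m\in\kappa}$ of one of two kinds. Either $|\sfb_m|\le N^{-50}$ for all $m$, or $\sfb_m=p_1(\eta_m)e^{ip_2(\eta_m)}$ for polynomials of degree at most $d$ with $|p_1|\le1$, $|p_2|\le N^{11}$ and $|\Im p_2|\le2$ on $\kappa$. Let $\|\cdot\|_\kappa$ be the norm whose unit ball is the closed absolutely convex hull of the atoms.

Call a function $f$ of $\eta\in\kappa$ \emph{slow} if $|\p_\eta^jf|\lesssim N^{10}\lambda^{-j}$ for $j\le d$. It then differs from a Taylor polynomial by $O(N^{-200})$ on $\kappa$. For polynomials of degree at most $d$, the supremum over $\kappa$ is comparable to the $L^2$ average $\langle\,\cdot\,\rangle_\kappa$. Therefore
\begin{equation}\label{slow}
\|fe^{i\psi}\|_\kappa\lesssim\langle f\rangle_\kappa+N^{-50}\qquad\text{if $f$ and $\psi$ are slow and $|\Im\psi|\le1$.}
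\end{equation}
The term $N^{-50}$ will only be multiplied by factors that are $O(N^{10})$, and we omit it from now on.

Let $\su=(\su_m)$ range over the components of $\rho_m$, $\p\rho_m$, $N^{-1}\xi\rho_m$, $N^{-1}\xi\,\p\rho_m$, $\cL_{A^r_N}\rho_m$ and $\p_t\tilde u_m$. Define
\[
U_\kappa(t,x)=\max_\su\ \sup_{\|\sfb\|_\kappa\le1}\ \sup_{y\in\R^4}\Bigl|\sum_{m\in\kappa}h_me^{i\vartheta_m(t,y)}\sfb_m\su_m(t,x)\Bigr| .
\]

\begin{lemma}\label{lem:U}
Almost surely, $\|U_\kappa\|_{L^\infty(L^2\cap L^\infty)}\la\nu(\kappa)^{1/2}$ for all $N\ge N_0$ with $N_0$ large, and all caps $\kappa$.
\end{lemma}
\begin{proof}
Condition on $g,\tilde g$. The sum is periodic in $y$. So $y$ and the polynomial atoms can be restricted to a net of cardinality $N^{C(d)}$, at the cost of an error $N^{-50}\sum|h_m||\su_m|$. Atoms of the first kind contribute the same amount, which is harmless as there are $O(N^4)$ terms. Bound the maximum over the net by the $\ell^p$ norm. For $p$ large in terms of $d$, Khintchine's inequality gives
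\[
\|U_\kappa(t,x)\|_{L^p_\omega}\lesssim N^\eps\max_\su\Bigl(\sum_{m\in\kappa}|\su_m(t,x)|^2\Bigr)^{1/2}.
\]
By Minkowski's inequality and Lemma~\ref{lem:rytov}, $\|U_\kappa(t)\|_{L^p_\omega(L^2_x\cap L^p_x)}\la\nu(\kappa)^{1/2}$. The function $U_\kappa$ is Lipschitz in $(t,x)$, and Lipschitz in $t$ with values in $L^2_x$, with constant $N^C\sum_{m\in\kappa}|h_m|c_m$. Passing to suprema therefore costs $N^{C/p}$. For each $N$ there are at most $N^C$ pairs $(N_0,\kappa)$, so the Borel-Cantelli lemma concludes the proof.
\end{proof}

A \emph{symbol} is a sequence $\sfb=(\sfb_m(t,x))$. We set
\[
S[\sfb\su]=\sum_mh_me^{i\vartheta_m}\sfb_m\su_m .
\]
At a fixed time, $\|\sfb\|_{\kappa,p}$ denotes the norm $\|\cdot\|_p$ of the function $x\mapsto\|\sfb(t,x)\|_\kappa$, where $p=*$ is allowed. Given $\mu$, we put $[\sfb]_p=\max_{\kappa\in\cT_\mu}\|\sfb\|_{\kappa,p}$. Since $\|\cdot\|_\kappa$ is a norm, Young's and Bernstein's inequalities in $x$ apply to these quantities.

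\begin{lemma}\label{lem:sum}
For every $\su$,
\begin{equation}\label{S1}
\|S[\sfb\su]\|_\infty\la\mu N^{-s}[\sfb]_\infty,\qquad\|S[\sfb\su]\|_2\la\mu N^{-s}[\sfb]_* .
\end{equation}
If $\su$ is $\rho$ or a component of $N^{-1}\xi\rho$, then
\begin{equation}\label{S2}
\|S[\sfb\su]\|_2^2\la\sum_{\kappa\in\cT_\mu}\nu(\kappa)\bigl(\|\sfb\|_{\kappa,*}^2+K^{-2}\|\nabla\sfb\|_{\kappa,*}^2\bigr).
\end{equation}
\end{lemma}
\begin{proof}
We have $|S[\sfb\su]|\le\sum_\kappa\|\sfb\|_\kappa U_\kappa$. Since $\#\cT_\mu\la\mu^2$, Cauchy-Schwarz gives $\sum_\kappa\nu(\kappa)^{1/2}\la\mu N^{-s}$. This proves \eqref{S1}.

For \eqref{S2}, split each $\sfb_m\su_m$ into its part at frequencies $\lesssim K$, its dyadic parts at frequencies $K\lesssim M\le N$, and its part above $N$. To the first and last parts assign $M=K$ and $M=N$. Let $S_{M,\kappa}$ be the resulting sum over $m\in\kappa$. By Lemma~\ref{lem:caps}, the Fourier supports of the $S_{M,\kappa}$, $\kappa\in\cT_\mu$, overlap $\la1+K^2(M/N)^2\sim M^2/K^2$ times.

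Every part except the first equals $M^{-1}k_M*\nabla(\sfb_m\su_m)$ with $\|k_M\|_1\lesssim1$. The supremum over $y$ in the definition of $U_\kappa$ then gives
\[
|S_{M,\kappa}|\lesssim M^{-1}|k_M|*\bigl((\|\nabla\sfb\|_\kappa+\|\sfb\|_\kappa)U_\kappa\bigr).
\]
The first part is bounded in the same way by an average of $\|\sfb\|_\kappa U_\kappa$. Now use Plancherel's theorem and Lemma~\ref{lem:U}, and sum over the $O(\log N)$ values of $M$.
\end{proof}

\subsection{The phase function}
Assume (H1) and write $\cA=B_{\le K}$ and $L=\p_t+\eta\cdot\nabla$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Regard $\Lambda_\kappa$ as a Fourier multiplier. For $\eta\in\kappa$ define
\begin{align*}
\psi_\kappa(t,x,\eta)&=-\int_0^t\bigl(\chi(r\Lambda_\kappa)\cA^\eta\bigr)(t-r,x-r\eta)\,dr,\\
R_\kappa(t,x,\eta)&=-\int_0^t\bigl(\Lambda_\kappa\chi'(r\Lambda_\kappa)\cA^\eta\bigr)(t-r,x-r\eta)\,dr .
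\end{align*}
Then $L\psi_\kappa=-\cA^\eta+R_\kappa$. The function $LR_\kappa$ is given by the same formula with $\Lambda_\kappa^2\chi''$.

If $r\Lambda_\kappa(\zeta)\le2$, then $|\p_\eta^j(r\eta\cdot\zeta)|\lesssim\lambda^{-j}$ on $\kappa$ for $j\ge1$. Differentiating the Fourier integrals shows that $\psi_\kappa$, $\p\psi_\kappa$, $R_\kappa$, $LR_\kappa$ and $(R_\kappa-\cA^\eta)^2$ are slow on $\kappa$, and hence on its subcaps. So is $L\cA^\eta$ under (H2).

We have $\Lambda_\kappa(\zeta)\lesssim|\zeta|$. Since $\Lambda_\kappa$ is a Euclidean norm, the operators $\chi(r\Lambda_\kappa)$ and $r\Lambda_\kappa\chi'(r\Lambda_\kappa)$ have kernels bounded in $L^1$. The second annihilates $\cA$ unless $r\gtrsim1/K$. Uniformly in $t$ and $\eta$ we obtain
\begin{equation}\label{phase}
\begin{gathered}
\|\nabla\psi_\kappa\|_2+\|R_\kappa\|_2+K^{-1}\|LR_\kappa\|_2\lesssim E^{1/2},\\
\|\cA\|_4+\|R_\kappa\|_4\la E^{1/2},\qquad\|\cA\|_\infty+\|R_\kappa\|_\infty\la KE^{1/2}\le N .
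\end{gathered}
\end{equation}
Write $\chi(r\Lambda_\kappa)=\chi(T\Lambda_\kappa)-\int_r^Tr'\Lambda_\kappa\chi'(r'\Lambda_\kappa)\,dr'/r'$. This expresses $\psi_\kappa$ as a superposition of integrals of $B^\eta$ over null segments. For every $1$-form $Z$ in place of $B$ it follows that
\begin{equation}\label{phaseLip}
\|\psi_\kappa[Z]\|_{L^\infty}\lesssim\log N\,\|Z\|_\cB .
\end{equation}

The next lemma is the velocity averaging estimate.

\begin{lemma}\label{lem:avg}
We have $\displaystyle\sum_{\kappa\in\cT_\mu}\nu(\kappa)\sup_{\eta\in\kappa}\|R_\kappa(\cdot,\eta)\|_{L^2L^2}^2\la\mu^{-2}N^{-2s}E$.
\end{lemma}
\begin{proof}
Extend $B$ by zero outside $[0,T']$. Then $R_\kappa$ is obtained from $-\cA^\eta$ by the space-time multiplier $\widehat{\chi'}((\tau+\eta\cdot\zeta)/\Lambda_\kappa(\zeta))$. Only frequencies with $T\Lambda_\kappa(\zeta)\ge1$ contribute on $[0,T']$, and for these $1\la\theta_\kappa^2|\zeta|^2$. By Plancherel's theorem and \eqref{slab}, the sum is $\la\mu^{-2}N^{-2s}\|\nabla B\|_{L^2L^2}^2$.
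\end{proof}

\subsection{Proof of Proposition~\ref{prop:param}}
For $m\in\kappa\in\cT_\mu$ put $\psi=\psi_\kappa(\cdot,\eta_m)$, $R=R_\kappa(\cdot,\eta_m)$ and
\[
\sa^\mu_m=P_{\le K}e^{i\psi}.
\]
We define
\[
\sa=\sa^K,\qquad\Phi_N=S[\sa\rho].
\]
This function has frequency $\sim N$ and depends on $B$ causally. Unless stated otherwise, $\mu=K$. Below we use \eqref{slow} under the convolution $P_{\le K}$, absorbing factors of $\eta$ into the slow function $f$. Note that $KN^{-s}=N^{-3\gamma}$, so losses of $N^{C\eps}$ are affordable.

\smallskip\noindent{\it Step 1: Bounds for the amplitude.}
We have
\[
\nabla\sa=iP_{\le K}(\nabla\psi\,e^{i\psi}),\qquad L\sa=iP_{\le K}\bigl((R-\cA^\eta)e^{i\psi}\bigr).
\]
By \eqref{slow}, \eqref{phase} and Bernstein's inequality,
\begin{equation}\label{amp}
[\sa]_\infty\lesssim1,\quad[\nabla\sa]_\infty\lesssim K,\quad[\p\sa]_\infty\la N,\quad[\p\sa]_*+[L\sa]_4\la E^{1/2},\quad[\nabla\p\sa]_*\la KE^{1/2}.
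\end{equation}
Under (H2), the formula
\[
L^2\sa=P_{\le K}\bigl(\bigl(iLR-iL\cA^\eta-(R-\cA^\eta)^2\bigr)e^{i\psi}\bigr)
\]
gives $[L^2\sa]_*\la KE^{1/2}+E\lesssim KE^{1/2}$. Thus all second derivatives of $\sa$ obey this bound. So do $\cA\nabla\sa$, $\cA L\sa$, $(\p\cA)\sa$ and $\cA^2\sa$, by H\"older's inequality. Hence
\begin{equation}\label{boxa}
[\Box_\cA\sa]_*\la KE^{1/2}.
\end{equation}

\smallskip\noindent{\it Step 2: The sup norm, the weighted bound and the data.}
We have
\[
\p\Phi_N=iS[\sa\,\xi\rho]+S[\p\sa\,\rho]+S[\sa\,\p\rho].
\]
The $L^\infty$ bound in \eqref{P1} follows from \eqref{S1} and \eqref{amp}. By \eqref{S1}, the last term is $\la KN^{-s}$ in $L^2\cap L^\infty$, which is acceptable in both \eqref{P1} and \eqref{P2}. For the other terms, and for $\Phi_N$ itself, \eqref{P2} follows from \eqref{S2} with $\sfb=f\sa$ or $\sfb=N^{-1}f\p\sa$. At $t=0$ we have $\sa=1$ and $\rho=\tilde u$. So $\Phi_N(0)=u_N(0)$, and
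\[
\p_t(\Phi_N-u_N)(0)=S[\p_t\sa\,\rho]+S[\p_t\rho-\p_t\tilde u].
\]
By \eqref{S2} and \eqref{S1} this is $\la N^{-s}(E^{1/2}+K)$ in $L^2$. This proves \eqref{P3}.

\smallskip\noindent{\it Step 3: The $L^4$ bound.}
Let $\su$ be $\rho$ or $N^{-1}\xi\rho$. We telescope $\sa$ over the values $\mu=2^{-j}K\ge1$. For the smallest one, \eqref{S1} bounds $S[\sa^\mu\su]$ by $N^{-s+C\eps}$ in $L^2\cap L^\infty$.

Let $\kappa\in\cT_{2\mu}$ lie in $\kappa'\in\cT_\mu$. The difference $\psi_\kappa-\psi_{\kappa'}$ vanishes at $t=0$, and $L(\psi_\kappa-\psi_{\kappa'})=R_\kappa-R_{\kappa'}$. For each $\eta\in\kappa$, therefore,
\[
\|\psi_\kappa-\psi_{\kappa'}\|_{L^\infty L^2}\lesssim\|R_\kappa\|_{L^2L^2}+\|R_{\kappa'}\|_{L^2L^2}.
\]
Write $e^{i\psi_\kappa}-e^{i\psi_{\kappa'}}=i\int_0^1(\psi_\kappa-\psi_{\kappa'})e^{i(r\psi_\kappa+(1-r)\psi_{\kappa'})}dr$. Then \eqref{slow}, Lemma~\ref{lem:sum} for $\cT_{2\mu}$, and Lemma~\ref{lem:avg} yield
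\[
\|S[(\sa^{2\mu}-\sa^\mu)\su]\|_2\la\mu^{-1}N^{-s}E^{1/2},\qquad\|S[(\sa^{2\mu}-\sa^\mu)\su]\|_\infty\la\mu N^{-s}.
\]
The $L^4$ norm is thus $\la N^{-s}E^{1/4}$ for each of the $O(\log N)$ values of $\mu$. Finally, $N^{-1}S[\p\sa\,\rho]$ is $\la N^{-1-s}E^{1/2}$ in $L^2$ and $\la KN^{-s}$ in $L^\infty$, hence $\la N^{-s}$ in $L^4$. This completes \eqref{P1}.

\smallskip\noindent{\it Step 4: The error.}
Put $\mathsf t=(L+i\cA^\eta)\sa$. By \eqref{leibniz},
\[
\cR_N=2iS[\mathsf t\,|m|\rho]+S[(\Box_\cA\sa)\rho]+2S[D_\cA^\alpha\sa\,D_{A^r_N,\alpha}\rho]+S[\sa\,\cL_{A^r_N}\rho].
\]
The symbols $\mathsf t$ and $\Box_\cA\sa$ have frequency $\lesssim K$. The last three terms are $\la KN^{-s}E^{1/2}$ in $L^\infty L^2$. For the second term this follows from \eqref{S2} and \eqref{boxa}, and for the other two from \eqref{S1} and \eqref{amp}. If $k$ is the kernel of $P_{\le K}$, then
\[
\mathsf t=iP_{\le K}(Re^{i\psi})+i\int k(y)\bigl(\cA^\eta(x)-\cA^\eta(x-y)\bigr)e^{i\psi(x-y)}\,dy .
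\]
The integral is $O(K^{-1}E^{1/2})$ in $[\,\cdot\,]_*$. To the first summand we apply \eqref{slow} and Lemma~\ref{lem:avg}. Then \eqref{S2} gives
\[
\|S[\mathsf t\,|m|\rho]\|_{L^2L^2}\la N\cdot K^{-1}N^{-s}E^{1/2}=N^{-3\gamma}E^{1/2}.
\]
Using \eqref{phase} instead of Lemma~\ref{lem:avg} gives the bound $N^{1/2}E^{1/2}$ in $L^\infty L^2$. Interpolation yields \eqref{P4} for $q$ close to $2$.

\smallskip\noindent{\it Step 5: Lipschitz dependence.}
The estimates above used the reality of $B$ only through the condition $|\Im\psi|\le1$ in \eqref{slow}. Let $Z=(B-B')/\|B-B'\|_\cB$, and let $B''$ lie on the segment from $B$ to $B'$. By \eqref{phaseLip}, the estimates hold for $B''+zZ$ whenever $z\in\mathbb C$ and $|z|\le c/\log N$. Both $\Phi_N$ and $\cR_N$ are holomorphic in $z$. Cauchy's formula bounds their derivatives at $z=0$ with the loss of a factor $\log N$. Integrating along the segment finishes the proof. \qed

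\section{The a priori energy bound}\label{sec:energy}

In this section $(A,\phi)=(A^{<n},\phi^{<n})$, sums run over $N_0\le N<2^n$, and
\[
B=A-A^r,\qquad\Phi=\sum_N\Phi_N[B],\qquad w=\phi-\Phi .
\]

\begin{proposition}\label{prop:energy}
Almost surely there is $N_0$ such that, for all $n$ with $2^n>N_0$, the conditions (H1) and (H2) hold on $[0,T]$ and $\|\p w\|_{L^\infty L^2}\lesssim E$.
\end{proposition}
\begin{proof}
For each $N$, with its own $K=N^{1/2}$, put $B^N=B-B_{\le K}$ and $D^N=\p+iB_{\le K}$. Define
\[
W=D_Bw+i\sum_NB^N\Phi_N,\qquad\text{so that}\qquad D_B\phi=W+\sum_ND^N\Phi_N .
\]
From now on $F$ is the curvature of $B$. Our energy is
\[
\cE=\frac12\sum_{\alpha<\beta}\|F_{\alpha\beta}\|_2^2+\frac12\sum_\alpha\|W_\alpha\|_2^2 .
\]
In the Coulomb gauge the first sum equals $\frac12(\|\nabla B\|_2^2+\|\p_tB_x\|_2^2)$.

At $t=0$, the fields $B$ and $w$ are $O(1)$ in $L^4$ by \eqref{blocks} and \eqref{gauss}. The norms $\|\nabla B\|_2$, $\|\p_tB_x\|_2$ and, by \eqref{P3}, $\|\p w\|_2$ are $O(N_0^{1-s})$. With \eqref{P2} this gives $\cE(0)\lesssim N_0^{2-2s}\le E^{1-\gamma}$. We assume $\cE\le E$ on $[0,T']$ and show that $\cE\lesssim E^{1-\gamma}$ there. For large $N_0$ a continuity argument then gives $\cE\le E$ on $[0,T]$.

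\smallskip\noindent{\it Step 1: First consequences.}
Condition (H1) holds, and $\|B_{\le K}\|_\infty\lesssim N$. Hence $|D^N\Phi_N|\lesssim N\Phi_N^\sharp$. Since $K\|B^N\|_2+\|\nabla B^N\|_2\lesssim E^{1/2}$, \eqref{P2} gives
\begin{equation}\label{highB}
N\|B^N\Phi_N^\sharp\|_2\lesssim N^{-2\gamma}E^{1/2}.
\end{equation}
Thus $\|D_Bw\|_2\lesssim E^{1/2}$. The diamagnetic and Sobolev inequalities give
\[
\|\nabla|w|\|_2+\|w\|_4+\|\phi\|_4\lesssim E^{1/2},\qquad\|\p w\|_2\lesssim E .
\]
By \eqref{blocks}, $\|A^r\|_{L^4\cap L^\infty}\lesssim E^{-\frac12-2\gamma}$. The current is
\begin{equation}\label{current}
J=\Im(\bar\phi W)+\sum_N\Im(\bar\phi D^N\Phi_N)+A^r|\phi|^2 .
\end{equation}
Its first and last terms are $O(E)$ in $L^{4/3}$. By \eqref{Hm1} and \eqref{P1}, the $N$th term of the sum has $\dot H^{-1}$ norm
\[
\lesssim(N^{-1}E+N^{-1/2})N^{\frac12-2\gamma}E^{1/4}\lesssim N^{-2\gamma}E .
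\]
So $\|\p_tB_0\|_2\lesssim\|J_x\|_{\dot H^{-1}}\lesssim E$, which gives (H2).

\smallskip\noindent{\it Step 2: The equations for $W$.}
From $\Box_A\phi=0$ and $[D_{B,0},D_{B,j}]=iF_{0j}$ we get
\[
D_B^\alpha W_\alpha=e_0,\qquad D_{B,0}W_j-D_{B,j}W_0=iF_{0j}w+e_j,
\]
where
\begin{align*}
e_0&=-\sum_N\bigl(\Box_{A^r+B_{\le K}}\Phi_N+iB^{N,\alpha}D^N_\alpha\Phi_N\bigr)-2iA^r\cdot W+|A^r|^2w,\\
e_j&=i\sum_N\bigl((F_{0j}-P_{\le K}F_{0j})\Phi_N-B^N_0D^N_j\Phi_N+B^N_jD^N_0\Phi_N\bigr).
\end{align*}
Since $\|A^r-A^r_N\|_\infty\la N^{-s}$ and $N\|\Phi_N^\sharp\|_2\lesssim N^{\frac12-2\gamma}$, the function $\Box_{A^r+B_{\le K}}\Phi_N$ differs from $\cR_N$ by $O(N^{-2\gamma})$ in $L^2$. By \eqref{P1}, \eqref{P4} and \eqref{highB}, all $e_\alpha$ are $O(E^{\frac12-\gamma})$ in $L^2L^2$.

\smallskip\noindent{\it Step 3: The current.}
We truncate $w$ by size, which is compatible with the gauge covariance. Put
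\[
w_N=\frac{w}{1+|w|^2/N^2},\qquad f_N=\min(|w|,|w|^2/N).
\]
Then
\[
|w_N|\le N,\qquad|D_Bw_N|\lesssim|D_Bw|,\qquad|w-w_N|\le f_N,\qquad|ww_N|\le Nf_N .
\]
Also $K\|f_N\|_2+\|\nabla f_N\|_2\lesssim E/K+E^{1/2}\lesssim E^{1/2}$. So \eqref{P2} gives
\begin{equation}\label{highw}
N\|f_N\Phi_N^\sharp\|_2\lesssim N^{-2\gamma}E^{1/2}.
\end{equation}
Let $\phi_N=w_N+\sum_{N'<N}\Phi_{N'}$ and $\Gamma=\sum_N\Im(\bar\phi_N\Phi_N)$. By \eqref{current} and the Leibniz rule,
\[
J=\Im(\bar wW)+\p\Gamma+J^e,
\]
where
\[
J^e=\Im(\bar\Phi W)+A^r|\phi|^2+\sum_N\Im\Bigl(\overline{(\phi-\phi_N)}\,D^N\Phi_N-\overline{D^N\phi_N}\,\Phi_N\Bigr).
\]
We claim that
\begin{equation}\label{Je}
\|J^e\|_2+\|\Gamma\|_2+\|w\Gamma\|_2\lesssim E^{\frac12-\gamma}.
\end{equation}
The first two terms of $J^e$ are bounded using the sup norms of $\Phi$ and $A^r$. The term $(w-w_N)D^N\Phi_N$ is bounded by \eqref{highw}. For $(D^Nw_N)\Phi_N$ write $D^Nw_N=D_Bw_N-iB^Nw_N$, and use \eqref{P1} and \eqref{highB}.

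In the terms $\Phi_{N'}D^N\Phi_N$ with $N'\ge N$, and $(\p\Phi_{N'})\Phi_N$ with $N'<N$, the derivative falls on the lower frequency. The $L^4$ bound in \eqref{P1} shows that these terms sum to $O(E^{\frac12-4\gamma})$. Next,
\[
\sum_{N'<N}\|B_{\le K}\Phi_{N'}\Phi_N\|_2\lesssim\|B\|_4\|\Phi_N\|_4\lesssim N^{-2\gamma}E^{1/2}.
\]
The bound for $\Gamma$ follows from $L^4\times L^4$ estimates in the same way. In $w\Gamma$, the terms $ww_N\Phi_N$ are bounded by \eqref{highw}, and the terms $w\Phi_{N'}\Phi_N$ as in the last display. This proves \eqref{Je}.

\smallskip\noindent{\it Step 4: The energy identity.}
Since $A^r$ solves the free Maxwell equations, $\p^\beta F_{\alpha\beta}=-J_\alpha$. Together with Step 2 this gives
\[
\frac{d\cE}{dt}=\Re\int\bigl(\bar W_je_j-\bar W_0e_0\bigr)+\int F_{0j}\bigl(\Im(\bar wW_j)-J_j\bigr).
\]
By the Gauss law $\p_jF_{0j}=-J_0$,
\[
-\int F_{0j}\p_j\Gamma=-\int J_0\Gamma=-\frac12\frac{d}{dt}\|\Gamma\|_2^2-\int\Gamma\bigl(\Im(\bar wW_0)+J^e_0\bigr).
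\]
Therefore
\[
\frac d{dt}\Bigl(\cE+\frac12\|\Gamma\|_2^2\Bigr)\lesssim E^{1/2}\Bigl(\sum_\alpha\|e_\alpha\|_2+\|J^e\|_2+\|w\Gamma\|_2\Bigr)+\|\Gamma\|_2\|J^e\|_2 .
\]
Integrating in time gives $\cE\lesssim E^{1-\gamma}$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $\omega$ and $N_0$ as in Proposition~\ref{prop:energy}. Constants may now depend on $N_0$. Let $N_1\ge N_0$ be a dyadic number to be chosen. For $2^n>N_1$ we keep $B=A^{<n}-A^r$, but redefine
\[
\Phi=\sum_{N_1\le N<2^n}\Phi_N[B],\qquad w=\phi^{<n}-\Phi,\qquad v=(B,w).
\]
Then $\|\p v\|_{L^\infty L^2}\le\mathsf E(N_1)$ uniformly in $n$. Primes denote the same objects for an index $n'>n$. Given a partition of $[0,T]$ into intervals $I_j=[t_{j-1},t_j]$, put
\[
X_j=2^{-\gamma n}+\sum_{i\le j}d_{I_i}(v,v').
\]

\subsection{Differences of connections}
By Lemma~\ref{lem:rays}, every part of the norm $\|B-B'\|_{\cB[0,t_j]}$ is $O(X_j)$, except possibly $\|\p(B_0-B_0')\|_{L^\infty L^2}$. The solutions are bounded in $L^4\times\cH$ independently of $N_1$. So \eqref{gauss} and Proposition~\ref{prop:param} give
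\[
\|\p(B_0-B_0')\|_{L^\infty([0,t_j];L^2)}\lesssim X_j+N_1^{-\gamma}\|B-B'\|_{\cB[0,t_j]},
\]
with a constant independent of $N_1$ and of the partition. We fix $N_1$ so large that
\begin{equation}\label{Bdiff}
\|B-B'\|_{\cB[0,t_j]}\lesssim X_j .
\end{equation}
At $t=0$ the Cauchy data of $B_x$ and $B_x'$ agree, and $w(0)=w'(0)$. By \eqref{gauss}, $\|\p(B_0-B_0')(0)\|_2\lesssim2^{-\gamma n}$. Then \eqref{P3} and its Lipschitz version give
\begin{equation}\label{d0}
d_0(v,v')\lesssim2^{-\gamma n}.
\end{equation}

\subsection{Estimates for the forcing terms}
Write $(A,\phi)=(A^{<n},\phi^{<n})$. The pair $v$ solves \eqref{forced} with
\begin{align*}
G&=-2iA^r\cdot D_Bw+|A^r|^2w-\sum_N\Box_A\Phi_N,\\
H&=\Im(\bar w\,\p\Phi+\bar\Phi\,\p w+\bar\Phi\,\p\Phi)+A|\phi|^2-B|w|^2 .
\end{align*}

\begin{lemma}\label{lem:forcing}
There is $c>0$ such that, for intervals of length at most $1$,
\begin{align*}
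\|(G,H)\|_{\cF[I]}&\lesssim|I|^c(1+\|w\|_{S^1[I]}),\\
\|(G-G',H-H')\|_{\cF[I_j]}&\lesssim|I_j|^c(1+\|w\|_{S^1[I_j]}+\|w'\|_{S^1[I_j]})X_j .
\end{align*}
\end{lemma}
\begin{proof}
\emph{The term $G$.} We bound it in $L^q(L^2\cap\dot H^{-1})$, which suffices since $q>2$. The terms containing $w$ are bounded in $L^2\cap L^{4/3}$ by H\"older's inequality. With $V=A^r-A^r_N+B^N$ we have
\[
\Box_A\Phi_N=\cR_N+2iV^\alpha D_{A^r_N+B_{\le K},\alpha}\Phi_N-(i\p_tB^N_0+V^\alpha V_\alpha)\Phi_N .
\]
This is $O(N^{-2\gamma})$ in $L^qL^2$ by \eqref{P1}, \eqref{P4} and \eqref{highB}. At low frequencies, $P_{\le1}\Box_A\Phi_N=P_{\le1}(\Box_A-\Box)\Phi_N$. In the first order term only the part of $A$ above frequency $N/100$ contributes, and it is $O(N^{-1/2})$ in $L^2$. The $L^4$ bound in \eqref{P1} then gives $O(N^{-2\gamma})$ in $L^{4/3}$.

\emph{The term $H$.} Call a function \emph{good} if it is bounded in $L^\infty_t(\dot B^0_{2,1}\cap L^{4/3})$. A good term contributes $O(|I|^{1/2})$ to every part of the $\cF$ norm.

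The cubic terms are good. Each factor is bounded in $\dot H^1$ or in $H^{1/2}\cap C^\gamma$, and at least one factor is of the second kind. By the standard paraproduct estimates, the product of any two such factors lies in $B^0_{2,1}$, and $C^\gamma$ functions are multipliers on $B^0_{2,1}$. All factors also lie in $L^4$.

For the quadratic terms we suppress complex conjugates. If $\|f\|_{L^2\cap L^{4/3}}+N^{-1}\|\nabla f\|_2\lesssim N^{-2\gamma}$, then $f$ is good with norm $O(N^{-2\gamma}\log N)$. By Proposition~\ref{prop:param} this applies to
\begin{equation}\label{good}
(P_{>N/100}w)\,\p\Phi_N,\qquad\Phi_N\,\p w_{\le100N},\qquad\Phi_N\sum_{N'\le100N}\p\Phi_{N'} .
\end{equation}
The remaining terms are
\[
Y_N=\Bigl(w_{\le N/100}+\sum_{N'<N/100}\Phi_{N'}\Bigr)\p\Phi_N,\qquad Y_N'=\Phi_N\,\p P_{>100N}w .
\]
In $\cP H_x$, the identity $\cP(f\nabla g)=-\cP(g\nabla f)$ turns them into terms of the types \eqref{good}. The function $Y_N$ has frequency comparable to $N$. Its norm is $O(N^{\frac12-2\gamma})$ in $L^2$ and $O(N^{1-2\gamma})$ in $L^4$. Hence
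\[
\|Y_N\|_{\dot H^{-1/2}}+\|\Delta^{-1}Y_N\|_\infty\lesssim N^{-2\gamma}.
\]
The function $Y_N'$ has frequency at least $N$ and is $O(N^{-2\gamma})$ in $L^2$. By Proposition~\ref{prop:KST}(i) and Bernstein's inequality,
\[
\|\Delta^{-1}Y_N'\|_{L^2L^\infty}\lesssim\sum_{M>N}M^{-2}\|\Phi_N\|_{L^\infty L^\infty}\|\p P_Mw\|_{L^2L^\infty}\lesssim N^{-2\gamma}\|w\|_{S^1[I]} .
\]
Summing over $N$ proves the first estimate.

\emph{Differences.} Every term above is multilinear in $A^r$, $B$, $w$, $\Phi_N$ and $\cR_N$. We replace one factor at a time by the corresponding difference. The blocks with $N\ge2^n$ contribute $O(2^{-\gamma n})$. For $N<2^n$, the differences of $\Phi_N$ and of $\cR_N$ obey the bounds used above with an additional factor $X_j$, by Proposition~\ref{prop:param} and \eqref{Bdiff}.
\end{proof}

\subsection{Convergence}
Let $\delta_0,C_*$ be given by Proposition~\ref{prop:stab} for $\mathsf E(N_1)$. The norm $\|(G,H)\|_{\cF[t_0,t_1]}$ is continuous in $t_1$ and vanishes at $t_1=t_0$. As long as it is at most $\delta_0$, Proposition~\ref{prop:stab} with $v'=v$ and Lemma~\ref{lem:forcing} bound it by $C|I|^c(1+C_*)$. Hence there is $\tau>0$, independent of $n$, such that on every interval of length at most $\tau$,
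\[
\|(G,H)\|_\cF\le\delta_0,\qquad\|(B_x,w)\|_{S^1}\le C_* .
\]
Take a partition of mesh at most $\tau$. Suppose that $X_{j-1}\lesssim2^{-\gamma n}$. For large $n$ we can apply Proposition~\ref{prop:stab} on $I_j$, using \eqref{d0} if $j=1$. With Lemma~\ref{lem:forcing} we get
\[
X_j\le CX_{j-1}+C\tau^cX_j .
\]
For small $\tau$ it follows by induction that $X_j\lesssim2^{-\gamma n}$ for all $j$, uniformly in $n'>n$.

Thus $B_x$ and $w$ converge in $S^1[0,T]$. Their initial values are fixed elements of $L^2$, so they also converge in $C^0H^1\cap C^1L^2$. By \eqref{Bdiff}, $A_0^{<n}=B_0$ converges in $Y^1[0,T]$. Since $A^r$ converges in $C^0H^s\cap C^1H^{s-1}$, this proves the assertions about $A^{<n}$.

For each fixed $N$, the functions $\Phi_N[B]$ converge in $C^0H^1\cap C^1L^2$, by Proposition~\ref{prop:param}. To sum over $N$, let $\tilde A=A^r_N+B_{\le K}$ and let $\tilde F$ be its curvature. The covariant energy inequality is
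\[
\frac d{dt}\|D_{\tilde A}\Phi_N\|_2\lesssim\|\cR_N\|_2+\|\tilde F\Phi_N\|_2 .
\]
The curvature of $B_{\le K}$ is $O(1)$ in $L^2$, and that of $A^r_N$ is $O(N^{1/2})$ in $L^\infty$. So the right side is $O(N^{-2\gamma})$ in $L^1_t$. Also $\|\tilde A\Phi_N\|_2\lesssim N^{-1/2}$. With \eqref{P3} we obtain
\[
\|\p\Phi_N\|_{L^\infty L^2}\lesssim\|\p u_N(0)\|_2+N^{-2\gamma}.
\]
After multiplication by $N^{s-1}$ the right side is square summable. By dominated convergence, $\Phi$ and hence $\phi^{<n}$ converge in $C^0H^s\cap C^1H^{s-1}$.

Finally, $A^{<n}$ converges in $C^0L^4$ and $\phi^{<n}$ converges in $C^0\cH$. So the currents converge in $C^0\dot H^{-1}$. As $s>\frac12$, the terms of $\Box_A\phi$ converge as distributions. The limit therefore solves (MKG-CG) with the data \eqref{data}. Since $T$ was arbitrary, the theorem follows. \qed

\section{Proof of Theorem~\ref{thm:sharp}}

Let $f\ne0$ have $\hat f\in C_c^\infty$, and let $m_k=(3\cdot2^k,0,0,0)$. For a large $k_0$ put
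\[
\phi_0=\sum_{k\ge k_0}2^{-k/2}e^{im_k\cdot x}f,\qquad\phi_1=\sum_{k\ge k_0}2^{k/2}e^{im_k\cdot x}f .
\]
These data lie in $H^s\times H^{s-1}$ for every $s<\frac12$. Randomization replaces $f$ in the $k$th terms by the finite sums
\[
f_k=\sum_jh_{m_k+j}\varphi_jf,\qquad\tilde f_k=\sum_j\tilde h_{m_k+j}\varphi_jf .
\]
For large $k_0$ the pairs $(f_k,\tilde f_k)$ are independent and identically distributed, and the truncation $|m|<2^n$ retains exactly the terms with $k\le n-2$.

Choose $0\le\chi\in C_c^\infty$ with $\int\chi|f|^2>0$. At $t=0$,
\[
\int\chi\,\Im\bigl(\overline{\phi^{<n}}\,\p_t\phi^{<n}\bigr)=\sum_{k\le n-2}\Xi_k+r_n,\qquad\Xi_k=\int\chi\,\Im(\bar f_k\tilde f_k),
\]
where $r_n$ collects the terms with two different indices $k\ne l$. These oscillate at frequency comparable to $2^{\max(k,l)}$, so integration by parts shows that $r_n$ converges almost surely. The variables $\Xi_k$ are independent and identically distributed. They are not almost surely zero, because $\Xi_k=\int\chi|f|^2$ when all $h_{m_k+j}=1$ and all $\tilde h_{m_k+j}=i$. Hence $\sum\Xi_k$ diverges almost surely.

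On the other hand, $\phi^{<n}(0)$ converges uniformly, almost surely. If $A_0^{<n}(0)$ converged in $L^1_{\rm loc}$, then
\[
\Im\bigl(\overline{\phi^{<n}}\,\p_t\phi^{<n}\bigr)=(\Delta-|\phi^{<n}|^2)A_0^{<n}
\]
would converge in distributions at $t=0$. This is a contradiction. \qed

\end{document}
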